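\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{The density one-half theorem for acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated acylindrically hyperbolic group with no nontrivial finite normal subgroup, and let $B_n$ be the ball of radius $n$ for a word metric or a geometric action. We study the quotient of $G$ by $|B_n|^d$ random elements of $B_n$. After a vanishing proportion of the ball is excluded, the quotient is acylindrically hyperbolic for $d<1/2$ and trivial for $d>1/2$. Nothing has to be excluded at small positive density, nor at any density if the generating set is suitably enlarged. This extends the phase transition of Gromov and Ollivier from hyperbolic groups to mapping class groups, $\mathrm{Out}(F_m)$ and rank one CAT(0) groups. The proof reads the relators in a combinatorial hyperbolic model. The same method shows that a random mapping class is not a product of sublinearly many reducible elements, which answers a question of Calegari and Maher.
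\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a group acting geometrically, that is, properly and cocompactly by isometries, on a proper geodesic space $X$. The examples to have in mind are Cayley graphs and CAT(0) spaces. Fix $x_0\in X$, write $|g|=d_X(x_0,gx_0)$, and let $B_n=\{g:|g|\le n\}$. Given $d\in(0,1)$, draw $\lfloor |B_n|^d\rfloor$ \emph{relators} independently and uniformly from $B_n$, and let $N$ be their normal closure. The group $G/N$ is a \emph{random quotient at density $d$}. We want to know for which densities it survives with high probability, meaning with probability tending to $1$ as $n\to\infty$.

For free groups, Gromov \cite{Gro} discovered a phase transition: the quotient is infinite and hyperbolic when $d<1/2$, and it collapses when $d>1/2$. Ollivier \cite{Oll} proved that the same transition occurs for every torsion-free non-elementary hyperbolic group. He also showed that torsion can cause an earlier collapse \cite{OllT}. More recently, Einstein, Krishna, Montee, Ng and Steenbock \cite{EKMNS} obtained a transition at $1/2$ in a density model designed for free products.

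Many other groups have a large supply of quotients because they are \emph{acylindrically hyperbolic} \cite{DGO,Osin}. These include mapping class groups, $\mathrm{Out}(F_m)$, non-elementary relatively hyperbolic groups, and CAT(0) groups that contain a rank one isometry and are not virtually cyclic. In this setting, Maher and Tiozzo \cite{MT2} studied the normal closure of one random element. Abbott, Berlyne, Mangioni, Ng and Rasmussen \cite{ABMNR} proved that the quotient by a fixed number of independent random walks remains acylindrically hyperbolic. Both works use small cancellation properties of the relators, and such properties fail well before density $1/2$, already in a free group. To our knowledge, no sharp density theorem was available for this class, or for mapping class groups. Our main result provides one.

\begin{thm}\label{main}
Let $G$ be an acylindrically hyperbolic group with no nontrivial finite normal subgroup, acting geometrically on $X$. There are $d_0\in(0,1/2]$ and subsets $\cT_n\subseteq B_n$, with $|\cT_n|/|B_n|\to1$, for which the following holds. Let $N$ be the normal closure of $\lfloor|B_n|^d\rfloor$ independent relators. Then, with high probability:
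\begin{enumerate}
\item if $d<1/2$ and the relators are uniform in $\cT_n$, then $G/N$ is acylindrically hyperbolic and $B_{cn}$ embeds in $G/N$, where $c>0$ does not depend on $n$;
\item if $d<d_0$ and the relators are uniform in $B_n$, the same conclusion holds;
\item if $d>1/2$ and the relators are uniform in $\cT_n$ or in $B_n$, then $G/N$ is trivial.
\end{enumerate}
\end{thm}

One cannot take $\cT_n=B_n$ in general. For some word metrics, rare elements of the ball kill the group at arbitrarily small density (Remark \ref{example}). Enlarging the generating set removes this obstruction.

\begin{thm}\label{gens}
Let $G$ be as above. Every finite generating set of $G$ is contained in a finite generating set for whose word metric one can take $d_0=1/2$.
\end{thm}

Thus the mapping class group of a closed surface of genus at least $3$ has generating sets for which the transition occurs exactly at $1/2$, with relators drawn from the whole ball. The proof also shows that below the transition every nontrivial element of $N$ is pseudo-Anosov.

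Relators can also be produced by a random walk $Z_n$ with step distribution $\mu$. We always assume that $\mu$ is \emph{admissible}: its support generates $G$ as a semigroup.

\begin{thm}\label{walk}
Let $G$ be as above, and let $\mu$ be admissible, with finite first moment and asymptotic entropy $h$. There are sets $\cT_n\subseteq G$ with $\mu^{*n}(\cT_n)\to1$ for which the following holds. With high probability, the quotient of $G$ by $\lfloor e^{dhn}\rfloor$ independent samples of $\mu^{*n}$, conditioned on $\cT_n$, is acylindrically hyperbolic if $d<1/2$, and finite cyclic if $d>1/2$.
\end{thm}

For unconditioned random words in a torsion-free hyperbolic group, Ollivier \cite{Oll} found a threshold given by the spectral radius. Theorem \ref{walk} says that the threshold for typical relators is given by the entropy.

Our proof shares the use of a hyperbolic model with the method by which Le Bars \cite{LB} proves a central limit theorem on CAT(0) spaces. He replaces the space by a hyperbolic model, the curtain model of \cite{PSZ}, and uses the combinatorics of that model to bring estimates back to the original metric. We work with another model built from closest-point projections, the projection complex of \cite{BBF,BBFS}. Its triangles are exact tripods up to a bounded number of edges, and we use this in three ways.
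\begin{itemize}
\item Most edges of the model path of an element are located near its geodesic in $X$. Hence matching model paths have matching lengths in $X$, although $X$ need not be hyperbolic.
\item Edges of the model behave like walls. They draw disjoint arcs on any diagram over $G$, in the manner of Dunwoody's tracks \cite{Dun} and of the canonical representatives of Rips and Sela \cite{RS}. This lets us run the first moment argument of Gromov and Ollivier on any bounded set of faces.
\item The errors in this construction are linear in the number of faces. We can therefore pass from bounded to arbitrary diagrams by the planar separator theorem, in place of the local-to-global principle for hyperbolicity used in \cite{Oll}.
\end{itemize}

The same tools give a second result. Calegari and Maher \cite{CM} proved that a random mapping class $Z_n$ is not a product of fewer than $cn/\log n$ reducible elements. They asked whether there is an upper bound of the same order \cite[Section 1.5]{CM}. The next theorem, applied to the curve graph, shows that there is none.

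\begin{thm}[Products of elliptic elements]\label{elliptic}
Let $G$ be a group with no nontrivial finite normal subgroup, with a non-elementary, cobounded, acylindrical action on a geodesic hyperbolic space $Y$. Let $\mu$ be admissible and finitely supported. There is $c>0$ such that, for large $n$,
\[
\mathbb P\big(Z_n\text{ is a product of at most $cn$ elliptic elements}\big)\le e^{-cn}.
\]
\end{thm}

For products of conjugates of generators in a free group, linear growth is known from the study of non-crossing matchings \cite{GK}. Our proof also rests on the scarcity of such matchings.

We do not determine the threshold for the whole ball and an arbitrary metric. It would be interesting to know it for the standard generators of a mapping class group.

Section \ref{background} collects the known results that we use. Section \ref{model} describes the model and the arcs it draws on diagrams. In Section \ref{random} we study random elements in the model. Section \ref{strategy} reduces acylindrical hyperbolicity of the quotient to an isoperimetric inequality, and Section \ref{proofs} proves this inequality and the four theorems.

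\section{Background}\label{background}

The letters $C$ and $c$ denote positive constants, independent of $n$, which may change from line to line.

\subsection{Acylindrical hyperbolicity}

An isometric action on $Y$ is \emph{acylindrical} if for every $r$ there are $r'$ and $m$ such that at most $m$ elements move each of two given points at distance $\ge r'$ by at most $r$. Suppose that $Y$ is geodesic and hyperbolic. Such an action is \emph{non-elementary} if its orbits are unbounded and the group is not virtually cyclic. There are then independent loxodromic elements \cite[Theorem 1.1]{Osin}, and the group is called \emph{acylindrically hyperbolic}. An element is \emph{elliptic} if it has bounded orbits. The action of a mapping class group on the curve graph is acylindrical \cite{Bow}, and its elliptic elements are the reducible and periodic ones.

A subgroup $H\le G$ is \emph{hyperbolically embedded} \cite{DGO} if there is a set $\Sigma\subseteq G$ with two properties. First, the Cayley graph $\Gamma(G,\Sigma\sqcup H)$ is connected and hyperbolic. Second, for each $m$, only finitely many elements of $H$ are joined to $1$ by a path of length $\le m$ that uses no $H$-labelled edge between vertices of $H$.

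\begin{thm}[{\cite[Theorem 1.2]{Osin}}]\label{osin}
A group is acylindrically hyperbolic if and only if it has an infinite proper hyperbolically embedded subgroup. In that case, it has a non-elementary, cobounded, acylindrical action on a hyperbolic graph.
\end{thm}

We also use the isoperimetric criterion for hyperbolicity \cite[III.H.2.9]{BH}. Suppose that a connected graph has a family of loops of bounded length such that every loop of length $m$ is, in the fundamental group, a product of at most $Cm$ conjugates of these loops. Then the graph is hyperbolic.

\subsection{Growth and entropy}

Let $G$ act geometrically on $X$. For each $g\in G$ we approximate a geodesic from $x_0$ to $gx_0$ by orbit points. This gives a sequence $g(0)=1,g(1),g(2),\dots$ in $G$, with $g(t)=g$ for all $t\ge\max(1,|g|)$. Write $g(s,t)=g(s)^{-1}g(t)$. There is an integer $c_0$ such that, for $s\le t$,
\begin{equation}\label{rough}
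|g(s,t)|\le t-s+c_0,\qquad\text{and}\qquad |g(s,t)|\ge t-s-c_0\ \text{ if }t\le |g|+1.
\end{equation}
Cutting geodesics shows that $|B_{m+t}|\le C^{t+1}|B_m|$, and that $|B_n|=e^{vn+o(n)}$ for some $v$. If $G$ is non-amenable, then $v>0$.

Let $\mu$ be an admissible measure with finite first moment on a finitely generated non-amenable group. Then $-\frac1n\log\mu^{*n}(Z_n)$ converges almost surely to a constant $h\in(0,\infty)$, the \emph{asymptotic entropy} \cite{KV}. If the group acts on a separable hyperbolic space with two independent loxodromic elements, the walk has positive drift in that space \cite[Theorem 1.2]{MT}.

\subsection{Planar separators}

\begin{thm}[Lipton--Tarjan \cite{LT}]\label{separator}
For every $\eta>0$ there is $k_0$ with the following property. From any planar graph with $k$ vertices one can delete at most $\eta k$ vertices so that each remaining component has at most $k_0$ vertices.
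\end{thm}

\section{Hyperbolic models for acylindrically hyperbolic groups}\label{model}

From now on, $G$ is finitely generated and has no nontrivial finite normal subgroup. We fix a non-elementary, cobounded, acylindrical action on a geodesic hyperbolic space $Y$, and a point $y\in Y$.

\subsection{Standard paths}

There is a loxodromic element $f$ whose maximal virtually cyclic subgroup is $H=\langle f\rangle$ \cite[Section 6.2]{DGO}. This subgroup is almost malnormal \cite{DGO} and torsion-free, so $G$ acts freely on ordered pairs of distinct cosets of $H$.

For distinct cosets $U,V$, let $\pi_U(V)$ be the set of $a\in U$ such that $ay$ is a closest point of $Uy$ to some point of $Vy$. The numbers $\operatorname{diam}(\pi_U(V)y\cup\pi_U(W)y)$ satisfy the projection axioms of \cite{BBF}; see \cite[Section 4.5]{DGO}. By \cite[Theorem 4.1]{BBFS}, a uniformly bounded, $G$-invariant modification $d_U(V,W)$ of these numbers satisfies the strong projection axioms of that paper. In particular $d_U$ is symmetric and satisfies the triangle inequality, and $d_U(V,V)$ is uniformly bounded.

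Fix a large $K$. The \emph{projection complex} $\cP$ has vertex set $G/H$. Distinct vertices $V,W$ are adjacent when $d_U(V,W)\le K$ for all $U\ne V,W$. For any distinct $V,W$, the cosets $U$ with $d_U(V,W)>K$ are the interior vertices of an embedded path $[V,W]$, the \emph{standard path}. We let $[V,V]$ be the constant path. We write $L(V,W)$ for the length of $[V,W]$, and we put
\[
o=H,\qquad L(g)=L(o,go).
\]

\begin{thm}[{\cite[Sections 2 and 3]{BBFS}}]\label{bbfs}
For large $K$, the graph $\cP$ is a quasi-tree on which $G$ acts acylindrically, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item Translates, reverses and subpaths of standard paths are standard.
\item The interior vertices of $[U,W]$ split into three consecutive parts: an initial segment of those of $[U,V]$, at most two further vertices, and a terminal segment of those of $[V,W]$.
\item If consecutive terms of $U_0,\dots,U_p$ are distinct and $d_{U_i}(U_{i-1},U_{i+1})>K$ for $0<i<p$, then $[U_0,U_p]$ is the concatenation of the paths $[U_{i-1},U_i]$.
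\end{enumerate}
\end{thm}

Here (i) comes from Lemma 2.2, Proposition 2.3 and Corollary 2.5 of \cite{BBFS}, (ii) is Lemma 3.6, and (iii) is Lemma 2.4 combined with (i).

The action of $G$ on oriented edges is free. Call the $G$-orbit of a path of length two a \emph{turn}. By freeness, a path is determined by its first edge and its sequence of turns. We write $\bar e$ for the reverse of an edge or path $e$.

\begin{rem}\label{short}
Closest-point projections to the sets $Uy$ are uniformly coarsely Lipschitz. So, given $C$, we can choose $K$ such that $L(g)\le1$ whenever $d_Y(y,gy)\le C$. An elliptic element moves some point of $Y$ by a uniformly bounded amount, and the action is cobounded. We may thus assume that every elliptic element has a conjugate with $L\le1$. We may also assume that $L\le1$ on any finite set given in advance.
\end{rem}

\begin{lem}\label{tripod}
In a triangle of standard paths with vertices $U,V,W$, let $a_U$ be the length of the longest common initial segment of the two sides leaving $U$, and define $a_V,a_W$ likewise. Then
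\[
L(U,V)-3\le a_U+a_V\le L(U,V).
\]
\end{lem}

\begin{proof}
The first inequality is Theorem \ref{bbfs}(ii). If the second fails, some edge $(U',V')$ of $[U,V]$ is crossed in this direction by $[U,W]$ and in the opposite direction by $[V,W]$. Then (i) gives both $L(U',W)=L(V',W)+1$ and $L(V',W)=L(U',W)+1$, which is absurd.
\end{proof}

Call a loop of length at most $9$ in $\cP$ \emph{short}. The lemma has the following consequences.
\begin{itemize}
\item A triangle of standard paths is homotopic to a conjugate of a short loop.
\item We have $2a_U=L(U,V)+L(U,W)-L(V,W)+O(1)$.
\item All but three edges of $[U,W]$ lie in $[U,V]\cup[V,W]$. In particular $L+3$ is subadditive, $L(g)\le 4d_\cP(o,go)$, and $L(g)\le C(|g|+1)$ for any geometric action.
\end{itemize}

\begin{lem}\label{concat}
There is $f_0\in H$ with the following property. For any $w_1,\dots,w_p\in G\setminus H$, there are $f_1,\dots,f_{p-1}\in\{1,f_0\}$ such that the standard path from $o$ to $w_1f_1\cdots f_{p-1}w_po$ is the concatenation of the paths $w_1f_1\cdots w_{i-1}f_{i-1}[o,w_io]$.
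\end{lem}

\begin{proof}
If $f_0$ is a large power of $f$, then $d_o(V,f_0V)>2K$ for all $V\ne o$. By the triangle inequality, $d_o(w_i^{-1}o,f_iw_{i+1}o)>K$ for one of the two choices of $f_i$. Apply Theorem \ref{bbfs}(iii).
\end{proof}

In particular $\cP$ is unbounded, so the action on it is non-elementary.

For each oriented edge $e=(U,V)$, choose a \emph{foot} $e^-\in\pi_U(V)$. By freeness we can do this equivariantly. Put $e^+=(\bar e)^-\in V$. If a loop $\alpha$ arrives at $U$ along $e_1$ and leaves along $e_2$, then $e_2^-=e_1^+f^j$ for some integer $j$. Let $\omega_U(\alpha)$ be the sum of these integers over all passages of $\alpha$ through $U$. This is a variant of the construction in \cite{HO}.

\begin{lem}\label{winding}
The number $\omega_U(\alpha)$ depends additively on the homology class of $\alpha$. A loop $\alpha$ of length $m$ satisfies $\sum_U|\omega_U(\alpha)|\le Cm$.
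\end{lem}

\begin{proof}
Identify $U$ with $\mathbb Z$. Then $\omega_U(\alpha)$ is the sum of the departure feet minus the sum of the arrival feet. It is thus the sum along $\alpha$ of an antisymmetric function on oriented edges, which gives the first claim.

Let $\alpha$ be short. If it leaves $U$ towards $V$ and next returns from $V'$, then $d_U(V,V')\le9K$ by the triangle inequality. The two corresponding feet are at bounded distance in $U$, because $f$ is loxodromic. Hence $\sum_U|\omega_U(\alpha)|\le C$. Coning off by standard paths writes any loop of length $m$ as a product of at most $m$ conjugates of short loops.
\end{proof}

\subsection{Arcs in diagrams}

\begin{Def}
A \emph{diagram} is a compact connected oriented planar surface $D$, a finite set of \emph{corners} on $\partial D$ meeting every boundary component, and a homomorphism $\rho$ to $G$ from the fundamental groupoid of $D$ based at the corners. The corners cut $\partial D$ into oriented \emph{sides}, labelled by $\rho$. A side labelled $g$ carries $L(g)$ \emph{marked points}, which stand for the edges of $[o,go]$ in order.
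\end{Def}

Consider an arc joining marked points on sides $s$ and $s'$. Start at the origin of $s$, follow $s$ to the arc, cross the arc, and go backwards along $s'$ to its origin. The value of $\rho$ on this path is the \emph{holonomy} of the arc.

\begin{lem}\label{arcs}
A diagram with $m$ sides contains a family of disjoint embedded arcs joining marked points, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item At most $27m$ marked points are not endpoints of arcs.
\item If an arc from $e$ to $e'$ has holonomy $u$, then $ue'=\bar e$.
\item The arcs fall into at most $32m$ \emph{bands}. The arcs of a band have the same holonomy, and they join consecutive marked points of one side, in reverse order, to consecutive marked points of one side.
\end{enumerate}
\end{lem}

We call the two runs of marked points the \emph{ends} of the band. They stand for two paths that are translates of each other, with opposite orientations.

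\begin{proof}
The case of a disc with at most two corners is immediate. Otherwise, triangulate $D$ with the corners as vertices, allowing a triangle to have repeated vertices. There are $t=m-2\chi(D)\le3m$ triangles and $(3t+m)/2\le5m$ edges. Put marked points on the interior edges by the same rule as on the sides. By Theorem \ref{bbfs}(i), this does not depend on their orientation.

Each triangle corresponds to a triangle of standard paths. At each of its vertices, join the points of the common initial segment by parallel arcs. By Lemma \ref{tripod}, these arcs can be drawn disjointly and leave at most nine points unjoined. Their union is a $1$-manifold in $D$. Starting at a marked point of $\partial D$ and following this $1$-manifold, we reach either another marked point of $\partial D$ or one of at most $27m$ unjoined points. Keep the arcs of the first kind. This gives (i). Along a lift of such an arc to the universal cover, all marked points stand for the same edge of $\cP$. Since $D$ is oriented, this gives (ii).

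No arc cuts off a disc without corners, since a standard path does not repeat an edge. Call two arcs \emph{parallel} if they cobound a rectangle without corners. Parallel arcs have the same holonomy. If each side is shrunk to a point and each corner is expanded to a segment, representatives of the parallel classes become edges of a triangulation of $D$ with $m$ boundary vertices. So there are at most $5m$ classes. Within a class, a run of endpoints can only be interrupted by a marked point that is not an endpoint. Cutting at these points gives at most $5m+27m$ bands.
\end{proof}

\section{Random elements and hyperbolicity}\label{random}

\subsection{Geodesics seen in the model}

Let $G$ act geometrically on $X$. For an integer $b\ge1$, let $\cE_b$ be the finite set of edges, with both orientations, of the paths $[o,go]$ with $|g|\le b+c_0$. Given $g$, we say that an edge is \emph{$b$-pinned at time $t$} if it lies in $g(t)\cE_b$. By freeness, only finitely many $u\in G$ satisfy $u\cE_b\cap\cE_b\ne\emptyset$. A pinned edge therefore determines $g(t)$ up to a bounded distance in $X$.

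\begin{lem}\label{pin}
Let $g\in G$ and $b\ge1$.
\begin{enumerate}[label=(\roman*)]
\item All but at most $3(t-s)/b$ edges of $[g(s)o,g(t)o]$ are $b$-pinned at a time in $[s,t]$.
\item There is $C_b$, independent of $g$, such that for all $t_0\le\dots\le t_j$,
\[
\sum_{i=1}^jL\big(g(t_{i-1},t_i)\big)\le L\big(g(t_0,t_j)\big)+\frac{6(t_j-t_0)}b+C_bj.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (i), divide $[s,t]$ into intervals of length at most $b$, using at most $(t-s)/b$ cuts. By Lemma \ref{tripod}, all edges except three per cut lie on the standard paths of the pieces.

For (ii), we may assume that $t_j\le|g|+1$, since the sequence $g(t)$ is constant afterwards. Apply Lemma \ref{arcs} to the disc whose sides are the $j$ pieces and the inverse of their product. Among the marked points on the pieces, at most $27(j+1)$ are not endpoints, and at most $L(g(t_0,t_j))$ are joined to the last side. The others form pairs, each of which stands for one edge of $\cP$ occurring in two different pieces.

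By (i), at most $6(t_j-t_0)/b$ points belong to a pair with a member that is not pinned during its own piece. For each remaining pair, the two pinning times differ by a bounded amount, by \eqref{rough}. They lie in different pieces, so each is at bounded distance from an end of its piece. The number of such points on each piece is bounded in terms of $b$.
\end{proof}

The elements that make little progress in the model have growth rate
\[
v_0=\inf_{\delta>0}\ \limsup_{m\to\infty}\frac1m\log\#\{g\in B_m:L(g)\le\delta m\}.
\]
Growth gaps like the next one were obtained by Yang \cite{Yang} in the presence of contracting elements. For word metrics on acylindrically hyperbolic groups, see the works of Choi \cite{Choi} and of Ding and Yang \cite{DY}. We claim no novelty for the insertion argument, and include it because we need the statement for our model.

\begin{prop}\label{gap}
We have $v_0<v$.
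\end{prop}

\begin{proof}
Let $\delta,\eta>0$ be small, and let $j=\lfloor\eta m\rfloor$. Let $W$ be the set of $g\in B_m\setminus B_{m/2}$ with $L(g)\le\delta m$. For $g\in W$, choose $j$ times among the multiples of $c_0+1$ in $(0,m/2)$. There are at least $(cm/j)^j$ choices. By \eqref{rough}, they give distinct factorizations $g=u_0\cdots u_j$.

Fix $s\notin H$, and choose $u_i'\in\{u_i,u_is\}$ outside $H$. Apply Lemma \ref{concat} to the sequence $u_0',s,u_1',s,\dots,s,u_j'$, and call the resulting product $g'$. Then $|g'|\le m+Cj$. By Lemma \ref{pin}(ii) with $b\ge6/\delta$, we have $L(g')\le3\delta m$, provided that $\eta$ is small in terms of $\delta$.

The path $[o,g'o]$ contains $j$ inserted translates of $[o,so]$. By freeness, the first edge of each one determines the corresponding prefix of $g'$. So $(u_0,\dots,u_j)$ is determined by $g'$, by $j$ edges of its standard path, and by $3j+1$ binary choices. Hence
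\[
|W|\Big(\frac{cm}j\Big)^j\le|B_{m+Cj}|\,2^{3j+1}\Big(\frac{3e\delta m}j\Big)^j.
\]
This gives $|W|\le(C\delta)^j|B_m|$, with $C$ independent of $\delta$ and $\eta$. Choose $\delta<1/(2C)$, and then choose $\eta$.
\end{proof}

\begin{prop}\label{biggap}
Let $S_0$ be a finite symmetric generating set on which $L\le1$. For large $M$, the word metric of $S_0\cup\{f^j:|j|\le M\}$ satisfies $v_0\le v/2$.
\end{prop}

\begin{proof}
In this proof, constants do not depend on $M$. Fix $s\in S_0\setminus H$. For large $M$, Theorem \ref{bbfs}(iii) applies to every product $f^{j_1}s\cdots f^{j_p}s$ with $M/2\le j_i\le M$. Its standard path determines the exponents, so $v\ge\frac12\log(M/2)$. It remains to bound $v_0$ independently of $M$.

Let $g\in B_m$ with $L(g)\le\delta m$, where $\delta<1$. We can write
\[
g=f^{j_0}s_1f^{j_1}\cdots s_pf^{j_p},\qquad s_i\in S_0\setminus H,\quad p\le m,\quad \sum_i|j_i|\le Mm.
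\]
This expression traces a path $\alpha$ of length $p$ from $o$ to $go$ in $\cP$. Each subloop of $\alpha$ corresponds to a subword that lies in $H$. Replacing such subwords by powers of $f$, we obtain an expression of the same form, with exponents $j_i'$, whose path $\alpha'$ is embedded.

For $s'\in S_0\setminus H$, the feet of the edge $(o,s'o)$ differ from $1$ and $s'$ by bounded powers of $f$. So, up to a bounded error for each passage, $\omega_U(\alpha\bar\alpha')$ is the sum of the exponents $j_i$ read at $U$, minus the exponent $j_i'$ read at $U$ if there is one. Lemma \ref{winding} gives $\sum|j_i'|\le(M+C)m$.

Now apply Lemma \ref{winding} to $\alpha'$ followed by $[go,o]$. It shows that $\sum|j_i'|\le Cm$ when the sum is restricted to the vertices of $\alpha'$ outside $[o,go]$. At most $\delta m+1$ indices are excluded from this sum.

There are at most $C^m$ choices for the letters from $S_0$, the excluded indices, and the exponents that are not excluded. The excluded exponents are at most $\delta m+1$ integers whose absolute values sum to at most $(M+C)m$. The number of choices for them has an exponential growth rate that tends to $0$ with $\delta$. Hence $v_0\le\log C$.
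\end{proof}

\subsection{Regular sequences of measures}

We now isolate the properties of the relators that we need. Let $(P_n)$ be probability measures on $G$. Suppose that each $r$ in the support of $P_n$ comes with a sequence $r(0)=1,\dots,r(n)=r$, with increments $r(s,t)=r(s)^{-1}r(t)$. Number the vertices of $[o,ro]$ from $0$ to $L(r)$, and put
\[
\tau(a)=\min\{t:L(r(t))\ge a\}.
\]
A subpath $I=[a,b]$ has \emph{time interval} $[\tau(a),\tau(b)]$ and \emph{duration} $T(I)=\tau(b)-\tau(a)$. Subpaths with no common edge have non-overlapping time intervals. Let $I^z$ be the subpath obtained by removing $z$ edges at each end of $I$. If no edge is left, we discard it and set $T(I^z)=0$.

\begin{Def}
Let $h>0$ and $0<\gamma\le1/2$. The sequence $(P_n)$ is \emph{$(h,\gamma)$-regular} if the following hold, uniformly in $r,r'$ in the support of $P_n$ and in $0\le s\le t\le n$.
\begin{enumerate}[label=(R\arabic*)]
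\item We have $P_n(r)\le e^{-hn+o(n)}$. As $r$ varies, $r(s,t)$ takes at most $e^{h(t-s)+o(n)}$ values.
\item We have $L(r(s,t))\le C(t-s)+o(n)$ and $L(r(s,t))=L(r(t))-L(r(s))+o(n)$.
\item For every $\eps>0$ there is $\xi>0$ such that, for large $n$, at most $e^{(1-\gamma)h(t-s)+\eps n}$ of the values of $r(s,t)$ satisfy $L\le\xi n$.
\item Fix $\zeta>0$ and let $z=\lceil\zeta n\rceil$. If subpaths $I$ of $[o,ro]$ and $I'$ of $[o,r'o]$ are translates of each other up to orientation, then $T(I^z)\le T(I')+o(n)$.
\end{enumerate}
\end{Def}

\begin{lem}\label{contain}
Assume \textup{(R2)}. Then $L(r(\tau(a)))=a+o(n)$. Moreover, the part of $[o,ro]$ between the vertices $L(r(s))+o(n)$ and $L(r(t))-o(n)$ is a subpath of $[r(s)o,r(t)o]$. There is no loss at the first end if $s=0$, or at the second if $t=n$.
\end{lem}

\begin{proof}
The jumps of $t\mapsto L(r(t))$ are $o(n)$, which gives the first claim. By Lemma \ref{tripod} and (R2), the paths $[o,ro]$ and $[o,r(t)o]$ share an initial segment of length $L(r(t))+o(n)$. Similarly, $[o,r(t)o]$ and $[r(s)o,r(t)o]$ share a terminal segment of length $L(r(t))-L(r(s))+o(n)$. The first two paths are equal if $t=n$, and the last two are equal if $s=0$.
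\end{proof}

\begin{prop}\label{regular}
The following sequences are regular.
\begin{enumerate}
\item The uniform measures on $B_n$, with $h=v$ and $\gamma=\min(1/2,\,1-v_0/v)$.
\item The uniform measures on suitable sets $\cT_n\subseteq B_n$ with $|\cT_n|/|B_n|\to1$, with $h=v$ and $\gamma=1/2$.
\item For $\mu$ as in Theorem \ref{walk}, the measures $\mu^{*n}$ conditioned on suitable sets $\cT_n$ with $\mu^{*n}(\cT_n)\to1$, with $h$ the entropy and $\gamma=1/2$. In this case there is $\lambda>0$ such that $L(r(s,t))=\lambda(t-s)+o(n)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We use the sequences of \eqref{rough}. Property (R1) is immediate. Property (R2) follows from subadditivity of $L+3$ and from Lemma \ref{pin}(ii), with $j=2$ and $b$ arbitrarily large. Property (R3) follows from (R1) when $t-s\le\eps n/(2v)$, and from the definition of $v_0$ otherwise.

For (R4), suppose that $uI=I'$ up to orientation and that $I^z$ is not discarded. Let $J$ consist of the first $z$ edges of $I$, and let $b=\lceil9/\zeta\rceil$. By Lemmas \ref{contain} and \ref{pin}(i), all but $\zeta n/3+o(n)$ edges of $J$ are $b$-pinned during the time interval of $J$. The same holds for $uJ$ in the path of $r'$. So some edge $e$ of $J$ is pinned at a time $s$ in the time interval of $J$, while $ue$ is pinned at a time $s'$ in that of $uJ$. Then $ur(s)x_0$ and $r'(s')x_0$ are at bounded distance.

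The last $z$ edges of $I$ give times $t$ and $t'$ in the same way. The values of $\tau$ are at most $|r|+1$, so \eqref{rough} gives
\[
T(I^z)\le t-s\le|t'-s'|+O(1)\le T(I')+O(1).
\]

(2) By Proposition \ref{gap}, there are $\delta,c>0$ such that, for large $m$, at most $e^{(v-c)m}$ elements of $B_m$ satisfy $L\le\delta m$. Fix $\eps>0$, and consider the condition
\[
L(r(s,t))\ge\delta(t-s)\quad\text{whenever }t-s\ge\eps n.
\]
Writing $r=r(0,s)r(s,t)r(t,n)$, we see that it fails for at most $e^{vn-c\eps n+o(n)}$ elements of $B_n$. Let $\cT_n$ be defined by this condition, with $\eps=\eps_n\to0$ slowly enough that $|\cT_n|/|B_n|\to1$. Properties (R1), (R2) and (R4) are inherited from (1). An increment with $L\le\xi n$ has $t-s\le\max(\eps_n,\xi/\delta)n$, so (R3) follows from (R1).

(3) By Kingman's theorem, $L(Z_n)/n$ converges almost surely to a finite constant $\lambda$. It is positive, since the walk has positive drift in $\cP$. Fix $k$, and consider the grid of times $\lfloor in/k\rfloor$, $0\le i\le k$. With high probability, all grid times $s<t$ satisfy
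\[
|L(Z_s^{-1}Z_t)-\lambda(t-s)|\le \frac nk,\qquad
|\log\mu^{*(t-s)}(Z_s^{-1}Z_t)+h(t-s)|\le \frac nk.
\]
This remains true if $k=k_n\to\infty$ slowly enough. Let $\cT_n$ be the set of endpoints of these trajectories. For $r\in\cT_n$, choose one such trajectory, and let $r(t)$ be its position at the last grid time $\le t$. Then (R1), (R2) and the formula for $L(r(s,t))$ hold. Property (R3) follows as in (2), and (R4) holds because $\tau(a)=a/\lambda+o(n)$.
\end{proof}

\section{Isoperimetric inequalities and general strategy}\label{strategy}

Let $R$ be a finite list of elements of $G$, with normal closure $N$. For $g\in N$, let $\|g\|_R$ be the least number of conjugates of elements of $R^{\pm1}$ whose product is $g$. The next criterion shows that it is enough to compare $\|g\|_R$ with the length of $g$ in the model.

\begin{prop}\label{criterion}
Suppose that $L(g)\ge12\|g\|_R$ for all $g\in N$. Then $G/N$ is acylindrically hyperbolic, and $N$ contains no nontrivial element that is elliptic on $Y$.
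\end{prop}

\begin{proof}
The second claim follows from Remark \ref{short}. Since $N$ is normal and $L(g)\le4d_\cP(o,go)$, a nontrivial element of $N$ moves every vertex by at least $3$. So $\cP\to\cP/N$ is a covering of simplicial graphs, and $H$ embeds in $G/N$ as the stabilizer of the image $o'$ of $o$. This subgroup is infinite and proper. By Theorem \ref{osin}, it suffices to show that it is hyperbolically embedded.

Call the following loops of $\cP/N$, with either orientation, \emph{cells}: the images of short loops, and the images of the translates of $[o,ro]$ for $r\in R$. Their lengths are bounded. We claim that a loop of length $m$ is a product of at most $3m$ conjugates of cells.

We may assume that the loop is based at $o'$. It lifts to a path from $o$ to $go$, with $g\in N$, which differs from $[o,go]$ by at most $m$ short loops. Let $\alpha(g)$ be the image of $[o,go]$. By Lemma \ref{tripod}, $\alpha(g_1g_2)$ and $\alpha(g_1)\alpha(g_2)$ differ by one cell, for $g_1,g_2\in N$. For $r\in R^{\pm1}$, the loop $\alpha(uru^{-1})$ differs by two cells from the image of
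\[
[o,uo]\,[uo,uro]\,[uro,uru^{-1}o].
\]
The first and third of these paths have opposite images, so this image is a conjugate of a cell. In total we use at most $m+4\|g\|_R\le m+L(g)/3\le3m$ cells. This proves the claim, and $\cP/N$ is hyperbolic.

Let $\Sigma$ be the image in $G/N$ of the set of elements $(e^-)^{-1}e^+$, where $e$ ranges over the oriented edges of $\cP$. Let $\Gamma=\Gamma(G/N,\Sigma\sqcup H)$. The feet descend to $\cP/N$, and the $\Sigma$-labelled edges of $\Gamma$ are exactly the pairs of feet of edges of $\cP/N$. Collapsing the cosets of $H$ is therefore a quasi-isometry $\Gamma\to\cP/N$, and $\Gamma$ is connected and hyperbolic.

Define $\omega_{o'}$ on loops of $\cP/N$ as in Lemma \ref{winding}. It is again additive on homology classes. It is bounded on the images of short loops by that lemma. It is bounded on the other cells because they form finitely many orbits. By the claim, $|\omega_{o'}|\le C_Rm$ on loops of length at most $m$, for a constant $C_R$ depending on $R$.

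Consider a path of length $m$ in $\Gamma$ from $1$ to $f^j$, with no $H$-labelled edge between vertices of $H$. It projects to a loop in $\cP/N$. At each intermediate passage through $o'$, the arrival and departure feet agree, and the closing passage contributes $-j$ to $\omega_{o'}$. Hence $|j|\le C_Rm$. This is the required finiteness.
\end{proof}

\section{Proof of the density theorem}\label{proofs}

\subsection{Counting estimates}

Let $(P_n)$ be $(h,\gamma)$-regular. We first bound the probability that parts of one relator are predictable. A \emph{rule} consists of non-overlapping integer intervals $I_1<\dots<I_q$ and a prescription of the turn at each interior vertex of each $I_j$, as a function of the turns at earlier vertices. An element $r$ \emph{obeys} the rule if the $I_j$ are subpaths of $[o,ro]$ and the turns of this path are as prescribed.

Fix $\eps>0$, and let $\xi$ be given by (R3). Call a time interval $[s,t]$ \emph{flat} for $r$ if $L(r(s,t))\le\xi n$.

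\begin{lem}\label{one}
Fix $\zeta>0$ and let $z=\lceil\zeta n\rceil$. Take a rule with $q$ intervals, all longer than $2z$, and integers $\kappa,\phi,q'\ge0$. Consider the event that:
\begin{enumerate}[label=(\alph*)]
\item $r$ obeys the rule, and $\sum_jT(I_j^z)=\kappa$;
\item there are at most $q'$ flat intervals, of total length $\phi$, that overlap neither each other nor the time intervals of the $I_j^z$.
\end{enumerate}
Its $P_n$-probability is at most
\[
\exp\big(-h(\kappa+\gamma\phi)+q'\eps n+(q+q'+1)\,o(n)\big),
\]
where $o(n)$ does not depend on the rule or on $q,q',\kappa,\phi$.
\end{lem}

\begin{proof}
Fix the endpoints of all the time intervals involved. There are at most $(n+1)^{2q+2q'}$ choices. Let $y_0,\dots,y_q$ be the increments of $r$ over the intervals complementary to the time intervals of the $I_j^z$. Subdivide these at the flat intervals, and apply (R3) to the flat pieces and (R1) to the others. The tuple $(y_0,\dots,y_q)$ takes at most
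\[
\exp\big(h(n-\kappa-\gamma\phi)+q'\eps n+(q+q'+1)\,o(n)\big)
\]
values. Since $P_n(r)\le e^{-hn+o(n)}$, it suffices to show that each tuple comes from at most $(Cn)^{2q+2}$ elements $r$.

If $q=0$, then $r=y_0$. Otherwise, let $\sigma_j$ be the subpath of $[o,ro]$ that starts with the last edge of $I_j$ and ends with the first edge of $I_{j+1}$. We let $\sigma_0$ start at $o$ and $\sigma_q$ end at $ro$. The errors in Lemma \ref{contain} are smaller than $z-1$ for large $n$. So $\sigma_j$ is a subpath of $r(t_j)[o,y_jo]$, where $t_j$ is the time at which the increment $y_j$ starts. Fix its position in that path, among at most $(Cn)^2$ possibilities.

Every turn of $[o,ro]$ is now either known, because it lies in some $\sigma_j$, or determined by the earlier turns through the rule. The first edge is that of $[o,y_0o]$. Hence the whole path is known. Finally, $r(t_q)$ sends a known edge of $[o,y_qo]$ to a known edge of $\sigma_q$. By freeness it is determined, and so is $r=r(t_q)y_q$.
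\end{proof}

\begin{prop}\label{isoperimetry}
Let $d<\gamma$, and let $R$ be a list of at most $e^{dhn}$ independent samples of $P_n$. There is $c>0$ such that, with high probability,
\[
L(g)\ge cn\,\|g\|_R\qquad\text{for all }g\in N.
\]
\end{prop}

\begin{proof}
We choose the constants in the following order. Take $\eta\in(0,1/10]$ with $d+\eta\le\gamma(1-5\eta)$. Let $k_0$ be given by Theorem \ref{separator}, and let $Q=\lceil128/\eta\rceil$. Take $\eps$ with $k_0(2Q+1)\eps\le h\eta/2$, and let $\xi$ be given by (R3). Put $\zeta=\xi/(20Q)$ and $z=\lceil\zeta n\rceil$.

\medskip\noindent\emph{Step 1: an event of high probability.}
A \emph{scheme} for $p\le k_0$ relators $r_1,\dots,r_p$ specifies, for each $i$, integers $\kappa_i,\phi_i\in[0,n]$ and at most $2Q$ non-overlapping subintervals of $[0,Cn]$, each longer than $2z$. Each subinterval is identified, by a translation or a reflection, with a \emph{source} interval in some $r_j$ with $j\le i$. If $j=i$, we require that every edge be identified with a strictly earlier edge. The number of schemes is polynomial in $n$.

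The relators \emph{realize} the scheme if every identification is induced by an element of $G$, and if each $r_i$ satisfies the conditions on durations and flat intervals in Lemma \ref{one}, with $\kappa_i$, $\phi_i$ and $q'=2Q+1$. Once $r_1,\dots,r_{i-1}$ are given, the identifications impose a rule on $r_i$. By Lemma \ref{one}, independent relators realize a given scheme with probability at most
\[
\exp\Big(-h\sum_{i\le p}(\kappa_i+\gamma\phi_i)+h\eta n/2+o(n)\Big).
\]
There are at most $e^{pdhn}$ tuples of $p$ distinct entries of $R$. So, with high probability, every scheme realized by distinct entries of $R$ satisfies
\begin{equation}\label{event}
\sum_{i\le p}(\kappa_i+\gamma\phi_i)\le(pd+\eta)n.
\end{equation}
We assume this from now on. The rest of the proof is deterministic.

\medskip\noindent\emph{Step 2: a minimal diagram.}
Let $g\in N$ with $k=\|g\|_R\ge1$. There is a diagram on a disc with $k$ holes, with one side on each boundary component, whose outer side is labelled $g^{-1}$. The other sides, which we call \emph{faces}, are labelled by entries of $R$ or their inverses. We index the marked points of a face labelled $r^{\pm1}$ by the edges of $[o,ro]$, using that $[o,r^{-1}o]$ is the reverse of $r^{-1}[o,ro]$.

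Apply Lemma \ref{arcs}. There are at most $64k$ bands, and at most $54k$ marked points that are not endpoints. A band between faces identifies two intervals of indices. It does so by a translation if the faces have opposite signs, and by a reflection if they have the same sign.

No arc joins the same edge $e$ of two faces labelled by the same entry $r$ with opposite signs. Indeed, its holonomy would satisfy $ur^{-1}\bar e=\bar e$, so $u=r$ by freeness. The curve surrounding the two holes and the arc would have image $ur^{-1}u^{-1}r=1$. Replacing its inside by a disc would give $\|g\|_R\le k-2$.

Call a face \emph{exposed} if more than $z$ of its marked points are not joined to a face. We shall prove that at least $\eta k$ faces are exposed. Then $L(g)+54k\ge\eta kz$, and the proposition follows.

\medskip\noindent\emph{Step 3: separating the diagram.}
Suppose that fewer than $\eta k$ faces are exposed. The faces and the bands between them form a planar graph, possibly with loops and multiple edges. Delete the exposed faces. Delete also the faces that carry more than $Q$ ends of bands, of which there are at most $\eta k$. By Theorem \ref{separator}, after deleting at most $\eta k$ further faces, each component has at most $k_0$ faces. Let $k'\ge(1-3\eta)k$ be the number of remaining faces.

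Consider one component. Let $r_1,\dots,r_p$ be the distinct entries of $R$ that label its faces, ordered so that their multiplicities satisfy $m_1\ge\dots\ge m_p$. Order the edges of these relators first by the index $i$ and then by position in $[o,r_io]$.

A band may identify two intervals of the same relator by a reflection. In that case, split it at the centre of the reflection, and drop the fixed edge if there is one. A band that identifies two intervals of the same relator by a translation has a nonzero shift, by Step 2. So every band in the component now has a \emph{later} end, each of whose edges is identified with a strictly earlier edge. Call the other end \emph{earlier}. Each face carries at most $2Q$ ends.

For a face $F$ of the component, define three total durations:
\begin{itemize}
\item $\kappa(F)$ is the sum of $T(I^z)$ over the later ends $I$ on $F$;
\item $\kappa'(F)$ is the sum of $T(I^{2z})$ over the earlier ends $I$ on $F$;
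\item $\beta(F)$ is the sum of $T(I^z)$ over the ends $I$ on $F$ of bands leading to deleted faces.
\end{itemize}
These trimmed subpaths cover all but at most $z+Q+8Qz\le10Qz$ edges of $F$. The complement in $[0,n]$ of their time intervals consists of at most $2Q+1$ intervals. By (R2) and Lemma \ref{contain}, the increment over each of them has $L\le10Qz+o(n)\le\xi n$, so they are flat. If $\phi(F)$ is their total length, then
\begin{equation}\label{partition}
n=\kappa(F)+\kappa'(F)+\beta(F)+\phi(F).
\end{equation}

\medskip\noindent\emph{Step 4: summing over the faces.}
We handle repeated relators as Ollivier does \cite{Oll}. Among the faces of the component labelled $r_i^{\pm1}$, let $F_i$ maximize $\kappa+\gamma\phi$, and call the maximum $a_i$. For every $j\le p$, the later ends longer than $2z$ on $F_1,\dots,F_j$ define a scheme realized by $r_1,\dots,r_j$. By \eqref{event}, $a_1+\dots+a_j\le(jd+\eta)n$. With $m_{p+1}=0$, summation by parts gives
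\[
\sum_im_ia_i=\sum_j(m_j-m_{j+1})(a_1+\dots+a_j)\le(d+\eta)n\sum_im_i.
\]
Now sum over all components. Since $\gamma\le1/2$, we have $2\kappa+\phi\le(\kappa+\gamma\phi)/\gamma$, and therefore
\begin{equation}\label{total}
\sum_F\big(2\kappa(F)+\phi(F)\big)\le(1-5\eta)nk'.
\end{equation}

If a band has earlier end $I$ and later end $J$, then (R4), applied to $I^z$ and $J^z$, gives $T(I^{2z})\le T(J^z)+o(n)$. There are $O(k)$ bands, so
\[
\sum_F\kappa'(F)\le\sum_F\kappa(F)+k\,o(n).
\]
The ends on a deleted face have total duration at most $n$, so (R4) also gives
\[
\sum_F\beta(F)\le3\eta nk+k\,o(n).
\]
Combining these bounds with \eqref{partition} and \eqref{total}, we obtain $5\eta nk'\le3\eta nk+k\,o(n)$. The error $o(n)$ does not depend on the diagram, and $k'\ge7k/10$. This is a contradiction for large $n$.
\end{proof}

\subsection{Proof of the phase transition}

\begin{proof}[Proof of Theorems \ref{main}, \ref{gens} and \ref{walk}]
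Take the sets $\cT_n$ of Proposition \ref{regular}, and put
\[
d_0=\min(1/2,\,1-v_0/v).
\]
This is positive by Proposition \ref{gap}. It equals $1/2$ for the generating sets of Proposition \ref{biggap}, where $K$ is chosen after $S_0$ as in Remark \ref{short}. So Theorem \ref{gens} will follow from Theorem \ref{main} with this value of $d_0$.

Below the stated thresholds, Proposition \ref{isoperimetry} applies, after increasing $d$ slightly to absorb the error in $|B_n|=e^{vn+o(n)}$. For large $n$, Proposition \ref{criterion} then shows that $G/N$ is acylindrically hyperbolic. A nontrivial $g\in N$ satisfies $cn\le L(g)\le C(|g|+1)$, so a ball of radius linear in $n$ embeds in $G/N$.

Now let $d>1/2$, and let $P_n$ be any of the three sequences of Proposition \ref{regular}. We use Gromov's birthday argument. Fix $s,s'\in G$. Suppose that there is a set $E$ with $|E|\le e^{hn+o(n)}$, and a measure $\nu$ on $E$ of mass at least $c$, such that
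\[
P_n(gs)\ge\nu(g)\quad\text{and}\quad P_n(gs')\ge\nu(g)\qquad\text{for all }g\in E.
\]
We claim that $s=s'$ in $G/N$ with high probability. Discard the points with $\nu(g)<c/(2|E|)$, which leaves mass at least $c/2$. Let $E_1$ be the set of $g\in E$ such that $gs$ occurs in the first half of $R$. As long as $\nu(E_1)<c/4$, each draw adds a new point to $E_1$ with probability at least $c/4$. So, with high probability, $\nu(E_1)\ge c'\min(1,|R|/|E|)$ for a constant $c'>0$. Since $|R|^2/|E|\to\infty$, the second half of $R$ meets $E_1s'$ with high probability. This proves the claim.

In the two ball models, take $s'=1$, and let $E$ be the set of $g$ such that both $g$ and $gs$ lie in the support of $P_n$. Then $|E|\ge|B_{n-|s|}|-o(|B_n|)\ge c|B_n|$, and we can take $\nu(g)=1/|B_n|$. Letting $s$ run over a finite generating set shows that $G/N$ is trivial.

For the random walk, let $S$ be a finite subset of the support of $\mu$ that generates $G$ as a semigroup. For $s,s'\in S$, let $E=\{g:gs,gs'\in\cT_n\}$. Then $\mu^{*(n-1)}(E)\to1$, and we can take $\nu=\min(\mu(s),\mu(s'))\,\mu^{*(n-1)}$ on $E$. So all elements of $S$ have the same image in $G/N$. This image generates $G/N$ as a semigroup, hence $G/N$ is finite cyclic.
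\end{proof}

\begin{rem}\label{example}
Let $A$ be a finitely generated simple group of exponential growth, for instance a Burger--Mozes group \cite{BM}, and let $G=A*\mathbb Z/2$. Fix a word metric on $A$, with growth rate $v_A$. Generate $G$ by the ball of radius $b$ in $A$ and the generator of $\mathbb Z/2$. Then $|B_n\cap A|\ge e^{v_Abn}$, while $|B_n|\le e^{(v_Ab+o(b))n}$ as $b\to\infty$. Given $d>0$, it follows that for large $b$ some relator drawn from $B_n$ is a nontrivial element of $A$, with high probability. The quotient then has order at most $2$. So the restriction to $\cT_n$ in Theorem \ref{main}(1) cannot be removed.
\end{rem}

\subsection{Products of elliptic elements}

\begin{proof}[Proof of Theorem \ref{elliptic}]
Let $\cT_b$ and $\lambda$ be as in Proposition \ref{regular}(3). We fix small $\theta,\zeta>0$, then a large $b$, and then let $n\to\infty$. Put $k=\lfloor n/b\rfloor$ and write $Z_n=r_1\cdots r_kr_{k+1}$. Here $r_1,\dots,r_k$ are independent with law $\mu^{*b}$, and $r_{k+1}$ is the remainder. All the factors have $L\le Cb$.

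Let $J=\{i\le k:r_i\in\cT_b\}$. For large $b$, we have $|J|\ge(1-\theta)k$ outside an event of probability exponentially small in $k$. Condition on such a set $J$. The $r_i$ with $i\in J$ are then independent with law $P_b$.

Suppose that $Z_n$ is a product of at most $k$ elliptic elements. By Remark \ref{short}, there is a diagram whose outer boundary has the sides $r_1,\dots,r_{k+1}$, and which has at most $k$ holes, each with one side and at most one marked point. Apply Lemma \ref{arcs}, with $m\le3k$. Keep only the bands with both ends on sides indexed by $J$. There are at most $96k$ of them.

The sides indexed by $J$ carry at least $(1-\theta)k(\lambda b-o(b))$ marked points. All but at most $82k+Cb(\theta k+1)$ of these lie on the bands we kept. For each such band, call the end that comes second along $r_1\cdots r_k$ the \emph{later} end. With our choice of constants, the later ends have total length at least $\lambda bk/3$. Remove $z=\lceil\zeta b\rceil$ edges at both extremities of each. If $\zeta$ is small, the remaining length is at least $\lambda bk/4$, so the total duration is at least $bk/4-k\,o(b)$.

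Fix the positions of the bands and the contribution $\kappa_i$ of each side to this duration. Given the earlier sides, the later ends longer than $2z$ on $r_i$ impose a rule on it. Apply Lemma \ref{one} successively to the sides in $J$, with $b$ in place of $n$ and with $q'=0$. The probability of these data is at most $\exp(-hbk/4+k\,o(b))$.

It remains to count the data. The ends of the bands are at most $192k$ disjoint intervals in an ordered set of at most $Cbk$ positions. The bands do not cross, because the diagram is planar. So their pairing is determined once we know which ends are later. Including the $\kappa_i$, there are at most $(Cb)^{Ck}=e^{k\,o(b)}$ possibilities. For large $b$, the total probability is therefore at most $e^{-hbk/5}$. Since $k=\lfloor n/b\rfloor$, the theorem follows.
\end{proof}

\begin{thebibliography}{EKMNS25}

\bibitem[ABMNR25]{ABMNR} C.~Abbott, D.~Berlyne, G.~Mangioni, T.~Ng and A.~Rasmussen. Random quotients preserve acylindrical and hierarchical hyperbolicity. Preprint, 2025.

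\bibitem[BBF15]{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara. Constructing group actions on quasi-trees and applications to mapping class groups. \emph{Publ. Math. IH\'ES}, 122:1--64, 2015.

\bibitem[BBFS19]{BBFS} M.~Bestvina, K.~Bromberg, K.~Fujiwara and A.~Sisto. Acylindrical actions on projection complexes. \emph{Enseign. Math.}, 65:1--32, 2019. arXiv:1711.08722.

\bibitem[Bow08]{Bow} B.~Bowditch. Tight geodesics in the curve complex. \emph{Invent. Math.}, 171:281--300, 2008.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BM00]{BM} M.~Burger and S.~Mozes. Lattices in product of trees. \emph{Publ. Math. IH\'ES}, 92:151--194, 2000.

\bibitem[CM15]{CM} D.~Calegari and J.~Maher. Statistics and compression of scl. \emph{Ergodic Theory Dynam. Systems}, 35:64--110, 2015. arXiv:1008.4952.

\bibitem[Cho25]{Choi} I.~Choi. Acylindrically hyperbolic groups and counting problems. Preprint, 2025.

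\bibitem[DGO17]{DGO} F.~Dahmani, V.~Guirardel and D.~Osin. Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. \emph{Mem. Amer. Math. Soc.}, 245(1156), 2017.

\bibitem[DY26]{DY} L.~Ding and W.~Yang. Growth gaps and exponential genericity in acylindrically hyperbolic groups. arXiv:2607.25578, 2026.

\bibitem[Dun85]{Dun} M.~Dunwoody. The accessibility of finitely presented groups. \emph{Invent. Math.}, 81:449--457, 1985.

\bibitem[EKMNS25]{EKMNS} E.~Einstein, S.~Krishna M~S, M.~Montee, T.~Ng and M.~Steenbock. Random quotients of free products. Preprint, 2025.

\bibitem[GK20]{GK} S.~Gadgil and M.~Krishnapur. Random words in free groups, non-crossing matchings and RNA secondary structures. Preprint, 2020.

\bibitem[Gro93]{Gro} M.~Gromov. \emph{Asymptotic invariants of infinite groups}. London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[HO13]{HO} M.~Hull and D.~Osin. Induced quasicocycles on groups with hyperbolically embedded subgroups. \emph{Algebr. Geom. Topol.}, 13:2635--2665, 2013.

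\bibitem[KV83]{KV} V.~Kaimanovich and A.~Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11:457--490, 1983.

\bibitem[LB22]{LB} C.~Le Bars. Central limit theorem on CAT(0) spaces with contracting isometries. arXiv preprint, 2022.

\bibitem[LT80]{LT} R.~Lipton and R.~Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.}, 9:615--627, 1980.

\bibitem[MT18]{MT} J.~Maher and G.~Tiozzo. Random walks on weakly hyperbolic groups. \emph{J. Reine Angew. Math.}, 742:187--239, 2018.

\bibitem[MT21]{MT2} J.~Maher and G.~Tiozzo. Random walks, WPD actions, and the Cremona group. \emph{Proc. Lond. Math. Soc.}, 123:153--202, 2021.

\bibitem[Oll04]{Oll} Y.~Ollivier. Sharp phase transition theorems for hyperbolicity of random groups. \emph{Geom. Funct. Anal.}, 14:595--679, 2004.

\bibitem[Oll05]{OllT} Y.~Ollivier. Effondrement de quotients al\'eatoires de groupes hyperboliques avec torsion. \emph{C. R. Math. Acad. Sci. Paris}, 341:137--140, 2005.

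\bibitem[Osi16]{Osin} D.~Osin. Acylindrically hyperbolic groups. \emph{Trans. Amer. Math. Soc.}, 368:851--888, 2016.

\bibitem[PSZ24]{PSZ} H.~Petyt, D.~Spriano and A.~Zalloum. Hyperbolic models for CAT(0) spaces. \emph{Adv. Math.}, 450, 2024.

\bibitem[RS95]{RS} E.~Rips and Z.~Sela. Canonical representatives and equations in hyperbolic groups. \emph{Invent. Math.}, 120:489--512, 1995.

\bibitem[Yan19]{Yang} W.~Yang. Statistically convex-cocompact actions of groups with contracting elements. \emph{Int. Math. Res. Not.}, 2019(23):7259--7323.

\end{thebibliography}
\end{document}
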